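\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{a4wide}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Bb}{\mathbf{B}}
\newcommand{\PU}{\mathrm{PU}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\smin}{\setminus}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}

\begin{document}
\title[A non-arithmetic ball quotient with rigid cone angles]{A new non-arithmetic ball quotient with rigid cone angles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a non-arithmetic lattice in $\PU(2,1)$ which is not commensurable with any lattice of Deligne--Mostow, of Deraux--Parker--Paupert or of Yu. Its quotient is birational to the projective plane and is branched along a rational sextic and a conic. In contrast with the orbifolds of Deligne--Mostow and Thurston, it does not lie in a continuous family of complex hyperbolic cone metrics: its cone angles cannot be deformed. Discreteness, the trace field and non-commensurability are all obtained from intersection numbers of the branch divisors.
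\end{abstract}

\maketitle

\section{Introduction}

Let $\Bb$ be the complex hyperbolic plane. The first non-arithmetic lattices in $\PU(2,1)$ are due to G.~D.~Mostow~\cite{Mostow}. In the work of Deligne--Mostow~\cite{DM} and W.~P.~Thurston~\cite{Thurston}, such lattices appear as special members of a continuous family. The space $\mathcal M_{0,5}$ carries complex hyperbolic metrics depending on real weights, and one gets a lattice when the cone angles are submultiples of $2\pi$. Couwenberg, Heckman and Looijenga~\cite{CHL} extended this picture to complex reflection arrangements.

Very few non-arithmetic lattices are known. The Deligne--Mostow examples in $\PU(2,1)$ form nine commensurability classes. They were told apart by Kappes--M\"oller~\cite{KM} and McMullen~\cite{McMullen}, who compared the uniformizing metric with its Galois conjugates. Koziarz and Nguyen~\cite{KN} then expressed the volumes of all these metrics as intersection numbers of boundary divisors. Deraux, Parker and Paupert~\cite{DPP1,DPP2} brought the number of classes to $22$, using series of triangle groups indexed by the order of the generating reflections. Recently C.~Yu~\cite{Yu} found a $23$rd class, which acts on a mirror of a three-dimensional lattice of~\cite{CHL}.

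Our purpose is to construct a further class, from an orbifold which is not a member of a family of cone metrics. As in~\cite{KN}, we compute with the branch divisors, and we never need matrices for the group.

In order to state the results, consider in $\Pb^2$, with affine coordinates $(b,c)$, the curves
\begin{align*}
C&:\quad 2+2b+2b^2+2bc+c^2=0,\\
D&:\quad c^2y^2+16c^3+y^3+18cy=27,\qquad\text{where } y=b^2-4c+5 .
\end{align*}
The conic $C$ is smooth. The sextic $D$ has six ordinary cusps, a node, and a singular point $O$ of type $A_5$. The two curves have contact of order four at two points $P_1,P_2$. Let $Z\to\Pb^2$ be the blow-up of $P_1,P_2$ with weights $(1,4)$ which separates $C$ from $D$, and let $E_1,E_2$ be the exceptional curves. Keeping the same letters for strict transforms, set
$$
\Delta=\tfrac34\,C+\tfrac23\,D+\tfrac23\,(E_1+E_2),\qquad X=Z\smin\{O\}.
$$
Recall that the \emph{adjoint trace field} of a lattice $\Gamma$ is $\Q(\tr\Ad\gamma,\ \gamma\in\Gamma)$. Our main result is the following.

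\begin{Theorem}\label{thm:main}
The orbifold $(X,\Delta)$ is the quotient of $\Bb$ by a lattice $\Gamma\subset\PU(2,1)$ with the following properties.
\begin{itemize}
\item[(i)] $\Gamma$ is generated by complex reflections of orders $3$ and $4$, it has one cusp, and its orbifold Euler characteristic is $\chi(\Gamma)=23/12$.
\item[(ii)] $\Gamma$ is not arithmetic, and its adjoint trace field is $\Q(\sqrt3)$.
\item[(iii)] For every lattice $\Gamma'$ commensurable with $\Gamma$, the numerator of $\chi(\Gamma')$ is divisible by $23$.
\item[(iv)] $\Gamma$ is not commensurable with any lattice in the $22$ classes of~\cite{DPP2}, nor with the lattice of~\cite{Yu}.
\end{itemize}
\end{Theorem}

Commensurability is understood up to conjugation by an isometry of $\Bb$. The uniformization induces a complex hyperbolic metric on $U=\Pb^2\smin(C\cup D)$, with holonomy $\rho:\pi_1(U)\to\Gamma$. On $\mathcal M_{0,5}$, the corresponding representation moves with the weights. Here it cannot move.

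\begin{Theorem}\label{thm:rigid}
Let $\rho_t:\pi_1(U)\to\PU(2,1)$ be a continuous path of representations with $\rho_0=\rho$. Then $\rho_t$ is conjugate to $\rho$ for all small $t$. In particular, the metric on $U$ admits no deformation which changes the cone angles along $C$ and $D$.
\end{Theorem}

No assumption is made on the images of the meridians under $\rho_t$. Thus $(X,\Delta)$ cannot be reached by varying real weights on its branch curves until they satisfy an integrality condition, as is done in~\cite{DM,Thurston,CHL}. We found it in a different way, as a Hurwitz space of covers of degree $10$ of the triangle orbifold $(2,4,6)$; see Appendix~\ref{app}.

Constructing ball quotients from the equality $c_1^2=3c_2$ goes back to Hirzebruch (see~\cite{BHH}). We use the orbifold version of Kobayashi, Nakamura and Sakai, which Deraux~\cite{Deraux1,Deraux2} applied to lattices of~\cite{DPP1,DPP2}. Other plane curves giving ball quotients appear in~\cite{Uludag,KRR}. The invariant behind (iii) is the one introduced in~\cite{KM}, which we compute here topologically.

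\begin{Remark}
Theorem~\ref{thm:rigid} concerns $\Gamma$ itself, and we make no claim about deformations of its finite covers. We also do not settle whether $\PU(2,1)$ contains infinitely many non-arithmetic classes.
\end{Remark}

\subsection*{Outline}
\begin{enumerate}
\item Section~\ref{sec:back} states the results that we quote.
\item In Section~\ref{sec:curves} we determine the singularities of $C\cup D$ from a parametrization of $D$. In Section~\ref{sec:unif} we deduce that $(X,\Delta)$ is a ball quotient.
\item In Section~\ref{sec:galois} we compute the K\"ahler class of every Galois conjugate of $\Gamma$ from its degrees on the compact curves $C,E_1,E_2$. This gives the trace field.
\item Section~\ref{sec:comp} contains the comparison with the known lattices, and Section~\ref{sec:rigid} the proof of Theorem~\ref{thm:rigid}.
\item The appendix explains where the curves come from.
\end{enumerate}

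\section{Background on orbifold ball quotients}\label{sec:back}

\subsection{Uniformization}
Let $Z$ be a normal projective surface and $\Delta=\sum(1-1/m_j)\Delta_j$, with integers $m_j\geq2$. Assume that $(Z,\Delta)$ is log canonical, and let $X$ be the complement of the finite set where it is not Kawamata log terminal (klt). Then $(X,\Delta)$ is an orbifold. Its Euler characteristic is $e^{\rm orb}=\sum_S e(S)/|G_S|$, where $S$ runs over the strata and $G_S$ is the local group along $S$.

\begin{Theorem}[\cite{KNS,Kobayashi}, see also \cite{Deraux1}]\label{thm:KNS}
If $K_Z+\Delta$ is ample and $(K_Z+\Delta)^2=3e^{\rm orb}(X,\Delta)$, then $(X,\Delta)$ is the orbifold quotient of $\Bb$ by a lattice of $\PU(2,1)$. The points of $Z\smin X$ correspond to the cusps of this lattice.
\end{Theorem}

\subsection{Reflections and Galois conjugates}
We view $\Bb$ as the set of negative lines for a Hermitian form of signature $(2,1)$. A \emph{reflection} is an element represented by a diagonalizable matrix with eigenvalues $(\zeta,1,1)$, $\zeta\neq1$. We call $\zeta$ its \emph{multiplier} and the $\zeta$-eigenline its \emph{root}. If the root is positive, the reflection is a rotation by $\zeta$ about a complex geodesic, its \emph{mirror}. If the root is negative, it is the only fixed point in $\Bb$.

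Let $\Gamma\subset\PU(2,1)$ be a lattice with adjoint trace field $k$. We will use the following facts.
\begin{itemize}
\item[(F1)] The field $k$ is a commensurability invariant, and $\Ad\Gamma$ is conjugate into $\mathrm{GL}_8(k)$ (\cite{Vinberg}, \cite[\S12]{DM}).
\item[(F2)] For every $\tau\in\operatorname{Aut}(\C)$, the group $\tau(\Gamma)\subset\mathrm{PGL}_3(\C)$ preserves a non-degenerate Hermitian form (\cite[Thm.~1.5]{BFMS}, see also \cite{BU}).
\item[(F3)] $\Gamma$ is locally rigid in $\PU(2,1)$ (\cite{GR} in the non-uniform case).
\end{itemize}

\subsection{K\"ahler classes}
Given a representation $\sigma:\Gamma\to\PU(2,1)$, choose a smooth equivariant map $f:\Bb\to\Bb$ and put
$$
\kappa^\sigma=\tfrac13c_1(f^*K_\Bb)\in H^2(\Gamma\backslash\Bb,\R).
$$
We write $\kappa$ when $\sigma$ is the inclusion. On a complex geodesic, $\kappa$ restricts to one half of the canonical class. Classes in the image of $H^2_c\to H^2$ have a well-defined product, and $\kappa^2$ is the volume in the normalization of~\cite{KN}.
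\begin{itemize}
\item[(F4)] If $\kappa^\sigma\cdot\kappa=\kappa^2$, then $\sigma$ is conjugate to the inclusion (\cite{BI,KoMa}).
\item[(F5)] For a representation of a cocompact Fuchsian group in $\PU(1,1)$, the Euler number is at most the hyperbolic one in absolute value. In case of equality, the representation is topologically conjugate to the given Fuchsian action, by a homeomorphism which preserves or reverses the orientation according to the sign (Milnor--Wood, and \cite{Goldman}).
\end{itemize}

\section{The sextic and the conic}\label{sec:curves}

Put $\omega=e^{2\pi i/3}$. We use homogeneous coordinates $[a:b:c]$, the affine chart being $a=1$. On the conic $s^2+t^2+1=0$, consider the map
$$
\nu(s,t)=[\,s:-t(1+2s):-(1+s^3)\,].
$$
In the affine chart, a substitution gives
\begin{equation}\label{eq:param}
c=-s^2-\frac1s,\qquad y=b^2-4c+5=-4s-\frac1{s^2}.
\end{equation}
With $u=s^3$, we have $cy=4u+5+u^{-1}$, $c^3=-(u+1)^3/u$ and $y^3=-(4u+1)^3/u^2$. It follows that the image of $\nu$ satisfies the equation of $D$.

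The map $\nu$ is given by cubic forms without common zero on the conic. The point $\nu(0,i)=[0:i:1]$ has a single preimage, at which $\nu$ is an immersion. Hence $\nu$ is birational onto a curve of degree $6$. This curve is $D$, which is therefore irreducible and rational.

\begin{Lemma}\label{lm:sing}
The singular points of $D$ are six ordinary cusps (where $2s^3=1$), one node (where $s=-\frac12$), and the point $O=[0:0:1]$, which is of type $A_5$.
\end{Lemma}

\begin{proof}
Assume $2s^3=1$. Then $t\neq0$ and $b\neq0$, so $s$ is a local parameter and $(c,y)$ are local coordinates on the plane. From~\eqref{eq:param} we get
$$
(c',y')=(0,0),\qquad (c'',y'')=(-6,-12/s),\qquad (c''',y''')=(12/s,48/s^2).
$$
The last two vectors are independent, so this branch is an ordinary cusp. The six points obtained are distinct, since $c=-3/(2s)$ and $b$ changes sign with $t$.

The two points with $s=-\frac12$ are mapped to $(b,c)=(0,\frac74)$. There $(b',c')=(4t,5)$, so the two branches are smooth and transverse.

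The two points with $s=\infty$ are mapped to $O$. Use the local coordinates $A=1/c$, $B=b/c$ and the parameter $z=1/s$. Then
$$
B=\pm2iz+O(z^2),\qquad B^2-4A=\frac{y-5}{c^2}=-4z^3+O(z^4).
$$
The two branches are thus $B^2-4A=\mp\frac i2B^3+O(B^4)$. They are smooth and have contact of order three.

These branches contribute $6+1+3=10$ to the sum of the $\delta$-invariants. This is the arithmetic genus of a sextic, so $D$ has no other singular point, and no other branch through these points.
\end{proof}

\begin{Lemma}\label{lm:inter}
The conic $C$ meets $D$ at six smooth points of $D$. The intersection multiplicity is $4$ at two of them, $P_1$ and $P_2$, and $1$ at the other four.
\end{Lemma}

\begin{proof}
Using $t^2=-1-s^2$, one checks the identity
\begin{equation}\label{eq:pullback}
s^2\,(2+2b+2b^2+2bc+c^2)=\bigl(t(1+s)-s\bigr)^2\,\bigl(1+2s-s^2-2t\bigr)
\end{equation}
along $\nu$. Indeed, both sides are equal to
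$$
s^6-8s^4-6s^3-8s^2-8s-1+2t\,(2s^4+s^3-2s^2+s+1).
$$
The norms of $t(1+s)-s$ and of $1+2s-s^2-2t$ with respect to $t\mapsto-t$ are
$$
(s^2+s+1)^2\qquad\text{and}\qquad g(s)=(s-1)^4+8s+4 .
$$
The roots of $g$ are simple: a common root of $g$ and $g'$ would satisfy both $(s-1)^3=-2$ and $s=-1$. Moreover $g$ does not vanish at $0,\pm i,\omega,\bar\omega,-\frac12$. When $2s^3=1$, we have $g(s)=6s^2+\frac92s+3\neq0$.

Above each root of either norm we have $t\neq0$, so exactly one of the two points is a zero of the corresponding factor. Hence~\eqref{eq:pullback} has two zeros of order $4$, above $\omega$ and $\bar\omega$, and four simple zeros. By Lemma~\ref{lm:sing} their images are distinct smooth points of $D$. The multiplicities add up to $12=C\cdot D$.
\end{proof}

\section{Uniformization of $(X,\Delta)$}\label{sec:unif}

Near $P_j$, choose coordinates $(u,v)$ such that $C=\{v=0\}$ and $D=\{v=u^4\}$. The surface $Z$ is obtained by blowing up with weights $1$ for $u$ and $4$ for $v$. The curve $E_j$ is rational, and $v/u^4$ is a coordinate on it. It crosses $C$ and $D$ transversally at the values $0$ and $1$. At the value $\infty$, the surface $Z$ has a quotient singularity of type $\frac14(1,-1)$, and $E_j$ is the image of a coordinate axis.

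Let $H$ be the pull-back of a line, and $E=E_1+E_2$. We have
$$
H^2=1,\quad H\cdot E_j=0,\quad E_j^2=-\tfrac14,
$$
$$
K_Z=-3H+4E,\quad C=2H-4E,\quad D=6H-4E .
$$
Therefore
\begin{equation}\label{eq:K}
K_Z+\Delta=\tfrac52H-E=\tfrac54\,C+4E,\qquad (K_Z+\Delta)^2=\tfrac{25}4-\tfrac12=\tfrac{23}4 .
\end{equation}

\begin{Lemma}\label{lm:ample}
The pair $(Z,\Delta)$ is log canonical, $O$ is its only non-klt point, and $K_Z+\Delta$ is ample.
\end{Lemma}

\begin{proof}
The log canonical threshold of $v^2=u^6$ is $\frac12+\frac16=\frac23$. So the pair is log canonical but not klt at $O$. At a cusp of $D$, it is the quotient of $\C^2$ by the reflection group $G_4$, of order $24$. At all other points it is a quotient of $\C^2$ by a finite abelian group.

By~\eqref{eq:K}, $K_Z+\Delta$ has degree $3$ on $C$ and $\frac14$ on $E_j$. Every other irreducible curve meets $C\cup E$, because its image in $\Pb^2$ meets the conic. The second expression in~\eqref{eq:K} shows that the degree is positive on such a curve. We conclude by the Nakai--Moishezon criterion.
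\end{proof}

\begin{Lemma}\label{lm:euler}
We have $e^{\rm orb}(X,\Delta)=23/12$.
\end{Lemma}

\begin{proof}
The special points of $Z$ are $O$ and the $17$ points below.
$$
\begin{array}{l|c|c}
\text{point}&\text{number}&\text{order of the local group}\\ \hline
\text{cusp of } D&6&24\\
\text{node of } D&1&9\\
C\cap D&4&12\\
E_j\cap D&2&9\\
E_j\cap C&2&12\\
\text{singular point of } Z&2&12
\end{array}
$$
The normalization of $D$ has $6+2+2+4+2=16$ points above them: six cusps, two above the node, two above $O$, four on $C$ and two on $E$. The curve $C$ contains six special points, and $E_j$ contains three. The open strata in $D$, $C$, $E_j$ thus have Euler characteristics $-14$, $-4$, $-1$.

Since $e(Z)=5$, we get $e(U)=5+(14+4+2)-18=7$. Hence
$$
e^{\rm orb}=7-\frac{14}3-\frac44-\frac23+\frac6{24}+\frac19+\frac4{12}+\frac29+\frac2{12}+\frac2{12}=\frac{23}{12}.\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, {\rm(i)}]
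By~\eqref{eq:K} and Lemma~\ref{lm:euler}, $(K_Z+\Delta)^2=3e^{\rm orb}$. Theorem~\ref{thm:KNS} and Lemma~\ref{lm:ample} give a lattice $\Gamma$ with one cusp and $\chi(\Gamma)=23/12$. It is the orbifold fundamental group of $(X,\Delta)$, that is
\begin{equation}\label{eq:pi1}
\Gamma=\pi_1(U)\big/\langle\!\langle\, m_C^4,\ m_D^3,\ m_{E_1}^3,\ m_{E_2}^3\,\rangle\!\rangle ,
\end{equation}
where $m_M$ denotes a meridian of the curve $M$. The group $\pi_1(U)$ is generated by meridians of $C$ and $D$. Their images in $\Gamma$ are reflections with multipliers $i$ and $\omega$.
\end{proof}

\section{Galois conjugates and intersection numbers}\label{sec:galois}

\subsection{The compact mirrors}
We write $r_M\in\Gamma$ for the image of a meridian $m_M$, and $\Gamma_M$ for the stabilizer of its mirror. The group $\Gamma_M$ commutes with $r_M$. It acts on the mirror through the orbifold fundamental group of the normalization of $M$. The table in Lemma~\ref{lm:euler} gives these groups for the compact mirrors.
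\begin{itemize}
\item[$\bullet$] For $E_j$, we get the triangle group $(3,4,4)$. It is generated by reflections $r_D$ and $r_C$, which rotate the mirror by $\omega$ and $i$.
\item[$\bullet$] For $C$, we get the group of a sphere with six points of order $3$. It is generated by reflections $r_D$ and $r_{E_j}$, which rotate the mirror by $\omega$.
\end{itemize}

Since $O$ is a smooth point of $Z$, we have $H^2_c(X,\R)=H^2(X,\R)=H^2(Z,\R)$. This space has basis $H,E_1,E_2$, and the product of Section~\ref{sec:back} is the intersection product of $Z$. By~\eqref{eq:K},
\begin{equation}\label{eq:kappa}
\kappa=\tfrac56H-\tfrac13E,\qquad \kappa^2=\tfrac{23}{36}=\tfrac13\chi(\Gamma),\qquad \kappa\cdot C=1,\qquad \kappa\cdot E_j=\tfrac1{12}.
\end{equation}

\subsection{The classes of the conjugates}
Let $\tau\in\operatorname{Aut}(\C)$ satisfy $\tau(\omega)=\omega$. By (F2), $\tau(\Gamma)$ preserves a Hermitian form. This form is indefinite, because $\Gamma$ contains non-trivial unipotent elements. We choose its sign so that it has signature $(2,1)$. Then $\tau$ is a representation of $\Gamma$ in $\PU(2,1)$, and it has a class $\kappa^\tau$.

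\begin{Lemma}\label{lm:roots}
The roots of $\tau(r_D)$ and $\tau(r_{E_j})$ are positive, and $\kappa^\tau\cdot E_j=\frac1{12}$. The root of $\tau(r_C)$ is positive if $\tau(i)=i$, and negative if $\tau(i)=-i$.
\end{Lemma}

\begin{proof}
The local group at a cusp of $D$ is finite, and is generated by two conjugates of $r_D$ with distinct roots. Its image under $\tau$ fixes a point of $\Bb$. If the roots of the images were negative, they would both be equal to this point. So the root of $\tau(r_D)$ is positive.

Let $W\subset\C^3$ be the fixed plane of $r_{E_j}$. The group $\Gamma_{E_j}$ acts on $\Pb(W)$ as the triangle group $(3,4,4)$. The adjoint trace field of this triangle group is
$$
\Q\bigl(\cos^2\tfrac\pi3,\ \cos^2\tfrac\pi4,\ \cos\tfrac\pi3\cos^2\tfrac\pi4\bigr)=\Q .
$$
So the actions of $\Gamma_{E_j}$ on $\Pb(W)$ and on $\Pb(\tau W)$ have the same adjoint character. They are Zariski dense, hence conjugate by a projective isomorphism $h$.

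The plane $\tau W$ is non-degenerate, being an eigenspace of an isometry of finite order. It cannot be definite, so it has signature $(1,1)$ and the root of $\tau(r_{E_j})$ is positive. The map $h$ sends the mirror in $\Pb(W)$ onto one of the two invariant discs of $\Pb(\tau W)$. The element $\tau(r_D)$ rotates the negative disc by $\omega$, and the other disc by $\bar\omega$. Hence $h$ sends the mirror onto the negative disc. In particular $\kappa^\tau\cdot E_j=\kappa\cdot E_j$.

It also follows that $\tau(r_C)$ rotates the negative disc by $i$. On the other hand, this rotation is $\tau(i)$ if the root is positive, and $\tau(i)^{-1}$ if the root is negative.
\end{proof}

\begin{Proposition}\label{prop:conj}
If $\tau(i)=-i$, then $\kappa^\tau=\frac13(H-E)$. Consequently
\begin{equation}\label{eq:ratio}
\frac{\kappa^\tau\cdot\kappa}{\kappa^2}=\frac8{23},\qquad \frac{(\kappa^\tau)^2}{\kappa^2}=\frac2{23}.
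\end{equation}
If $\tau(i)=i$, then $\kappa^\tau=\kappa$.
\end{Proposition}

\begin{proof}
By Lemma~\ref{lm:roots}, $\kappa-\kappa^\tau$ is orthogonal to $E_1$ and $E_2$. So $\kappa-\kappa^\tau=\frac n3H$ for some real number $n$, and
$$
\kappa^\tau\cdot C=1-\tfrac{2n}3 .
$$

Assume $\tau(i)=-i$. The group $\tau(\Gamma_C)$ commutes with $\tau(r_C)$, so it fixes the root of $\tau(r_C)$, which is a point of $\Bb$. Hence $\kappa^\tau\cdot C=0$ and $n=\frac32$. This gives $\kappa^\tau=\frac13(H-E)$, $\kappa^\tau\cdot\kappa=\frac29$ and $(\kappa^\tau)^2=\frac1{18}$, whence~\eqref{eq:ratio}.

Assume now $\tau(i)=i$. Then $r_C$, $r_D$, $r_{E_j}$ and their images under $\tau$ all have positive roots, and $\tau$ preserves their multipliers. We compare degrees on two curves.

First, consider a general line of $\Pb^2$. Its local groups are generated by conjugates of $r_C$ and $r_D$. They act by the same characters on $K_\Bb$ and on $f^*K_\Bb$, where $f$ is a $\tau$-equivariant map. The quotient of these two bundles thus descends to a line bundle on the line. Its degree is $n$, so $n\in\Z$.

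Next, consider $C$. The group $\tau(\Gamma_C)$ preserves the mirror of $\tau(r_C)$, and each of the six elliptic generators rotates this mirror by $\omega$. The same argument, applied to the canonical bundles of the two mirrors, shows that $2(\kappa-\kappa^\tau)\cdot C=\frac{4n}3$ is an integer. So $3$ divides $n$.

By (F5) we have $|\kappa^\tau\cdot C|\leq1$, which leaves $n=0$ or $n=3$. If $n=3$, then $\kappa^\tau\cdot C=-1$. By (F5) again, the actions of $\Gamma_C$ on the two mirrors are then conjugate by a homeomorphism reversing the orientation. The elliptic generators would rotate the second mirror by $\bar\omega$, a contradiction. Hence $n=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, {\rm(ii)}]
Let $k$ be the adjoint trace field of $\Gamma$. The local group at a point of $C\cap D$ contains an element $\gamma$ with eigenvalues $(\omega,i,1)$. We have
$$
\tr\Ad\gamma=|1+\omega+i|^2-1=1+\sqrt3,
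$$
so $\sqrt3\in k$.

Conversely, let $\tau\in\operatorname{Aut}(\C)$ fix $\omega$ and $i$. By Proposition~\ref{prop:conj} and (F4), the representation $\tau$ is conjugate to the inclusion. So $\tau$ fixes $k$ pointwise. It follows that $k\subset\Q(\omega,i)\cap\R=\Q(\sqrt3)$.

Finally, choose $\tau$ with $\tau(\omega)=\omega$ and $\tau(i)=-i$. It is non-trivial on $k$, and $\tau(\Gamma)$ is not relatively compact. Therefore $\Gamma$ is not arithmetic.
\end{proof}

\section{Comparison with the known lattices}\label{sec:comp}

The first ratio in~\eqref{eq:ratio} is the invariant of Kappes and M\"oller. For the two non-uniform Deligne--Mostow classes with trace field $\Q(\sqrt3)$, its values are $\frac5{17}$ and $\frac7{22}$~\cite{KM}. We now show that its denominator can be read off the Euler characteristic of any commensurable lattice. This allows a comparison with lattices for which only $\chi$ has been computed. Divisibility of Euler characteristics is used in a different way in~\cite{DPP2,Yu}, together with cusp volume estimates.

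\begin{proof}[Proof of Theorem~\ref{thm:main}, {\rm(iii)}]
After conjugating $\Gamma'$, we may assume that $\Gamma\cap\Gamma'$ has finite index in $\Gamma$ and in $\Gamma'$. Fix $\tau$ with $\tau(\omega)=\omega$ and $\tau(i)=-i$.

The group $\tau(\Gamma')$ preserves the same Hermitian form as $\tau(\Gamma)$. Indeed, $\Gamma'$ has a normal subgroup of finite index contained in $\Gamma$. The image of this subgroup is irreducible, so its invariant form of signature $(2,1)$ is unique up to a positive factor.

Thus $\kappa$ and $\kappa^\tau$ are defined for every finite index subgroup $\Gamma''\subset\Gamma'$. They vanish on the cusp groups, since this can be checked on $\Gamma\cap\Gamma''$. So they come from compactly supported classes. Their products are multiplied by the degree in finite covers, and so is $\chi$. From~\eqref{eq:kappa} and~\eqref{eq:ratio}, we get on $\Gamma''\backslash\Bb$
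\begin{equation}\label{eq:int}
(3\kappa)\cdot(3\kappa^\tau)=9\cdot\frac8{23}\cdot\frac{\chi(\Gamma'')}3=\frac{24}{23}\,[\Gamma':\Gamma'']\,\chi(\Gamma').
\end{equation}

We now choose $\Gamma''$. By (F1), $\Ad\Gamma'$ is conjugate to a finitely generated subgroup of $\mathrm{GL}_8(\Q(\sqrt3))$. Take a large prime $p$ with $p\equiv1 \pmod{12}$ and $p\equiv2\pmod{23}$. It splits in $\Q(\sqrt3)$. Let $\Gamma''$ be the kernel of reduction modulo a prime above $p$. Its index divides
$$
|\mathrm{GL}_8(\mathbb F_p)|=p^{28}\prod_{j=1}^8(p^j-1).
$$
Since $2$ has order $11$ modulo $23$, this index is prime to $23$.

Suppose that a root of unity is an eigenvalue of $\Ad\gamma$ for some $\gamma\in\Gamma''$. Then its order is a power of $p$ and its degree over $\Q$ is at most $16$, so it is equal to $1$. Hence $\Gamma''$ is torsion-free and its cusp groups are unipotent.

On the manifold $\Gamma''\backslash\Bb$, the classes $3\kappa$ and $3\kappa^\tau$ are first Chern classes of line bundles. The canonical bundle is trivial on the cusps, because Heisenberg translations preserve the standard holomorphic volume form of the Siegel domain. So $3\kappa$ comes from $H^2_c(\Gamma''\backslash\Bb,\Z)$, and the number~\eqref{eq:int} is an integer. It follows that $23$ divides the numerator of $\chi(\Gamma')$.
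\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, {\rm(iv)}]
A lattice commensurable with $\Gamma$ is non-uniform and has adjoint trace field $\Q(\sqrt3)$. Among the $22$ classes of~\cite[Appendix~A.11]{DPP2}, exactly two have these properties, and the lattice of~\cite[Thm.~1.1]{Yu} gives a third one. These classes contain the following lattices (the three values are collected in~\cite{Yu}).
$$
\begin{array}{l|c}
\text{lattice}&\chi\\ \hline
\text{Deligne--Mostow, weights }(3,3,5,6,7)/12,\text{ with symmetry }\Z/2\Z&17/96\\
\text{Mostow's }\Gamma(6,1/6)&11/144\\
\text{Yu's }\Lambda_{29}&43/72
\end{array}
$$
None of these numerators is divisible by $23$, and we conclude by (iii).
\end{proof}

\section{Rigidity of the cone angles}\label{sec:rigid}

We prove Theorem~\ref{thm:rigid} by showing that the self-intersections of $C$ and $D$ determine the multipliers of their meridians. This is a version, for representations, of the proportionality relations for branch curves in~\cite{BHH}. Throughout, $t$ is small and the dependence on $t$ is not written.

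\subsection{A character along each branch curve}
Let $M$ be $C$ or $D$. Let $\Pi_M$ be the fundamental group of a punctured tubular neighborhood of the part of $M$ where $C\cup D$ is smooth. The meridian $m_M$ is central in $\Pi_M$.

The group $\rho(\Pi_M)$ acts on the mirror as a lattice, hence irreducibly on the fixed plane of $\rho(m_M)$. The element $\rho_t(m_M)$ has a simple eigenvalue close to the multiplier of $\rho(m_M)$, and a complementary invariant plane. The group $\rho_t(\Pi_M)$ preserves this plane and still acts irreducibly on it. By Schur's lemma, $\rho_t(m_M)$ is a reflection. We denote its multiplier by $q$ for $M=D$, and by $q'$ for $M=C$.

For $g\in\Pi_M$, choose a matrix representing $\rho_t(g)$, and let $\lambda(g)$ be its eigenvalue on the root of $\rho_t(m_M)$. Then
$$
\theta_M(g)=\lambda(g)^3/\det g
$$
does not depend on the matrix, and is a character of $\Pi_M$. We have $\theta_D(m_D)=q^2$ and $\theta_C(m_C)=q'^2$.

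Resolve the cusps of $D$, its node, $O$, $P_1$ and $P_2$ by ordinary blow-ups until the total transform has normal crossings. The strict transforms are smooth rational curves with
$$
\tilde D^2=36-6\cdot6-4-12-2\cdot4=-24,\qquad \tilde C^2=4-2\cdot4=-4 .
$$
In the abelianization of $\Pi_M$ we have the standard relation (see~\cite{Mumford})
\begin{equation}\label{eq:mumford}
m_M^{\tilde M^2}\,\prod_x z_x=1 .
\end{equation}
Here $x$ runs over the points where $\tilde M$ crosses another component of the total transform, and $z_x$ is a meridian of that component.

\subsection{Local contributions}
At each of the resolved points, $C\cup D$ is locally given by a weighted homogeneous equation which is quadratic in one variable. The local fundamental group is generated by two meridians $m_1,m_2$. The strict transforms meet only the last exceptional curve. Its meridian $z$ is an orbit of the weighted circle action, so it is central. Explicitly,
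$$
z=(m_1m_2)^3\ \text{ at a cusp and at } O,\qquad z=m_1m_2\ \text{ at the node},\qquad z=(m_1m_2)^4\ \text{ at } P_j .
$$

Represent $\rho_t(m_1)$ and $\rho_t(m_2)$ by matrices with a double eigenvalue $1$. Their roots are distinct, as they are for $t=0$. They span an invariant plane $W$, and both matrices act trivially on $\C^3/W$. Being central, $z$ preserves the two roots, with eigenvalues $\lambda_1,\lambda_2$, and $\det z=\lambda_1\lambda_2$. The values of the characters on $z$ along the two roots are therefore $\lambda_1^2/\lambda_2$ and $\lambda_2^2/\lambda_1$. We get the following.
\begin{itemize}
\item[$\bullet$] At a cusp, $m_1$ and $m_2$ are conjugate in the local group. So $\lambda_1=\lambda_2$ and $\theta_D(z)^2=\det z=q^6$.
\item[$\bullet$] At $O$, the product of the values along the two branches is $\det z=q^6$. At the node, it is $q^2$.
\item[$\bullet$] At $P_j$, the action on $W$ is irreducible, since for $t=0$ it is that of the triangle group $(3,4,4)$. So $\lambda_1=\lambda_2$ and $\theta_C(z)^2=\theta_D(z)^2=(qq')^4$.
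\item[$\bullet$] At a transverse point of $C\cap D$, the two meridians commute. Each has eigenvalue $1$ on the root of the other, by continuity. So $\theta_D(m_C)=q'^{-1}$ and $\theta_C(m_D)=q^{-1}$.
\end{itemize}

\subsection{Proof of Theorem~\ref{thm:rigid}}
Apply $\theta_D^2$ and $\theta_C^2$ to~\eqref{eq:mumford}. We obtain
\begin{align*}
1&=q^{-96}\cdot q^{36}\cdot q^{12}\cdot q^{4}\cdot(qq')^8\cdot q'^{-8}=q^{-36},\\
1&=q'^{-16}\cdot(qq')^8\cdot q^{-8}=q'^{-8}.
\end{align*}
By continuity, $q=\omega$ and $q'=i$ for all small $t$.

At $P_j$, the loop $z$ is the meridian $m_{E_j}$. It acts trivially on $\C^3/W$, and on $W$ by a scalar whose square is $(qq')^4=\omega$. This scalar is independent of $t$ and different from $1$. So $\rho_t(m_{E_j})$ is diagonalizable with constant eigenvalues, and it has order $3$.

By~\eqref{eq:pi1}, $\rho_t$ factors through $\Gamma$. By (F3), it is conjugate to $\rho$. \qed

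\appendix
\section{The plane as a Hurwitz space}\label{app}

Nothing in this appendix is used above. For $(b,c)\in\C^2$, set
$$
T(w)=(w^2+bw+c)^2-w^2+b^2-2c+2,\qquad R(w)=w^4+bw^3+cw^2+bw+1,
$$
and let $A(w)=w^6T(w)$ and $A^*(w)=w^4T(1/w)$. Then
$$
A-A^*=(w^2-1)R^2 .
$$
Indeed, both sides are anti-palindromic of degree $10$, and their five leading coefficients agree. The function
$$
\varphi=\Bigl(\frac{A+A^*}{A-A^*}\Bigr)^2=1+\frac{4AA^*}{(w^2-1)^2R^4}
$$
is invariant under $w\mapsto1/w$, so it is a rational function of $x=w+1/w$. For general $(b,c)$ it has degree $10$, and its multiplicities above $0,\infty,1$ are
$$
(2,2,2,2,2),\qquad(4,4,1,1),\qquad(6,1,1,1,1).
$$
The simple poles are $x=\pm2$, and the four simple points above $1$ come from the roots of $T$.

The equation of $C$ is $T(1)=0$. So $C$ is the locus where one of these four points meets the pole $x=2$. Along $D$ we have
$$
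T(w)=\Bigl(w-\frac{t(1+s)}s\Bigr)^2\,(w^2-2tw+2s-s^2),
$$
so two of the four points meet each other there.

\begin{Remark}
The weights in $\Delta$ were suggested by the following heuristic, which we do not justify here. View $\varphi$ as a map to the hyperbolic triangle orbifold $(2,4,6)$, and pull back the uniformizing local system of rank two. Such pull-backs are a classical source of algebraic isomonodromic deformations~\cite{Doran}. The result has projectively non-trivial monodromy at six points. Twist it so that the monodromy is a reflection at the five points other than $x=2$. Its parabolic cohomology then has dimension three, and plays the role of the cohomology of the rank one local system in~\cite{DM}. The local exponents of the periods predict the cone angles $2\pi/3$ along $D$ and $2\pi/4$ along $C$.

The map $\varphi$ has points of full multiplicity $2$, $4$ and $6$ above the three vertices. So none of the three angles of the triangle can be varied without creating new singular points. This is what led us to expect Theorem~\ref{thm:rigid}.
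\end{Remark}

\end{document}
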